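\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem*{dichthm}{Dichotomy Theorem}
\newtheorem*{nonthm}{Non-Rigidity Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tl}{\tilde}

\begin{document}

\title[Failure of quasisymmetric rigidity]
{Failure of quasisymmetric rigidity\\ for unimodal maps of order less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quasisymmetric rigidity fails for S-unimodal maps of every
critical order $\ell\in(1,2)$. For almost every value of the entropy in
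$(\log\sqrt2,\log 2)$, the conjugacy between two maps of order $\ell$ is
either smooth or nowhere quasisymmetric. We deduce that Sullivan's
conjecture on conjugacies between infinitely renormalizable maps is false
in each of these orders. In order two, rigidity is known to hold.
\end{abstract}

\maketitle

\section{Introduction}

Given a real number $\ell>1$, let $\UU_\ell$ be the class of
{\it S-unimodal maps of order $\ell$},
$$
   f:[-1,1]\to[-1,1],\qquad f(x)=\varphi(|x|^\ell),
$$
where $\varphi\in C^3[0,1]$ has negative derivative and non-positive
Schwarzian derivative $S\varphi$, and $-1$ is a repelling fixed point of
$f$. The basic examples are $x\mapsto a-1-a|x|^\ell$, $1\le a\le 2$.

{\it Quasisymmetric rigidity} is the principle, put forward by Sullivan in
the late 1980's, that a topological conjugacy between two such maps with
only repelling cycles should be quasisymmetric (see \cite{Su} and the
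historical account in \cite{CvS}). For infinitely renormalizable maps with
arbitrary real exponent $\ell>1$, it is recorded as Sullivan's conjecture
in \cite[Conjecture 1]{J}.

For integer orders the principle is a theorem. It was proved for quadratic
polynomials by Lyubich \cite{L} and by Graczyk and \'Swi\c atek \cite{GS},
for real polynomials with real critical points of even order by Kozlovski,
Shen and van Strien \cite{KSS}, and for $C^3$ maps with critical points of
integer order by Clark and van Strien \cite{CvS}. These proofs extend the
map to a complex neighborhood of the critical point. For other orders, the
results we know of concern special combinatorics, such as Feigenbaum maps
\cite{J} and maps with a non-recurrent critical point (see
\cite[\S 1.1]{CvS}), and they confirm the principle. It is known to fail
for two maps of {\it different} orders \cite[\S 1.3]{CvS}.

Orders below two might seem the most favorable ones, since they share with
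the quadratic case the decay of geometry \cite{Sh}. We show that in these
orders rigidity fails for typical combinatorics.

\begin{dichthm}
There is a set $\Sigma\subset(\sqrt2,2)$ of full Lebesgue measure with the
following property. Let $1<\ell<2$ and $s\in\Sigma$. Then the maps in
$\UU_\ell$ with topological entropy $\log s$ have only repelling cycles and
form a single topological class. The conjugacy between any two of them
either is a $C^3$ diffeomorphism of $(-1,1)$ or is not quasisymmetric on any
interval. The class splits into infinitely many quasisymmetric classes.
\end{dichthm}

These maps are non-renormalizable. Applying the theorem on successive
renormalization levels, we disprove the conjecture stated in \cite{J}, even
for maps of equal order.

\begin{nonthm}
For every $\ell\in(1,2)$ there are topologically conjugate infinitely
renormalizable maps $f,\tl f\in\UU_\ell$, with $\varphi$ and $\tl\varphi$
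real analytic, such that the conjugacy is not quasisymmetric even on the
postcritical set.
\end{nonthm}

The bound $\ell<2$ cannot be replaced by $\ell\le 2$ in either theorem, by
\cite{CvS}. We do not decide what happens for orders $\ell>2$ that are not
even integers.

Our starting point is the idea of Avila, Kahn, Lyubich and Shen
\cite[\S 3]{AKLS}. The marking of a ``child'' puzzle piece is a lift of the
marking of its parent. In normalized coordinates such lifts can be iterated
indefinitely without leaving a compact family, and this yields rigidity. We
use the same mechanism in the opposite direction. For typical combinatorics,
the critical value of a child can be placed anywhere in the parent. So if the
conjugacy is quasisymmetric, its blow-ups form a compact family that is
invariant under {\it all} lifts by $|x|^\ell$. We prove that for $\ell<2$ such
a family contains only affine maps. The reason is that long sequences of lifts
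produce M\"obius changes of variable, and a suitable M\"obius change followed
by one more lift expands the space of quadrilaterals.

The paper is organized as follows. In \S\ref{sec 2} we show that almost every
tent map has a dense supply of children. The core of the argument is
\S\ref{sec 3}, which deals with families invariant under lifts and involves no
interval dynamics. In \S\ref{sec 4} we apply it to the blow-ups of a conjugacy
and prove both theorems.

Lifts of partial conjugacies by folding branches already appear, in order
two, as the ``critical pull-back'' of Jakobson and \'Swi\c atek \cite{JS}. The
way we spread smoothness from one periodic point is standard: compare
\cite{MM,APP}, where smoothness of a conjugacy is derived from absolute
continuity, from equality of multipliers, or from smoothness at one point.

\medskip
{\bf Notation and terminology.}\\
$c_n=f^n(0)$, and $[c_2,c_1]$ is the {\it core} of $f$; objects related to
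$\tl f$ carry a tilde.\\
$T_s(x)=1-s|x|$, $|x|\le 1/(s-1)$, is the {\it tent map} of slope
$s\in(1,2]$.\\
$\nu(f)$ is the kneading sequence of $f$, and $\nu_s=\nu(T_s)$. A kneading
sequence is {\it aperiodic} if it is infinite and not eventually periodic.\\
An increasing map $h$ is {\it $M$-quasisymmetric} ($M$-qs) on $E\subset\R$ if
$$
  |x-y|\le|y-z|\ \Longrightarrow\ |h(x)-h(y)|\le M|h(y)-h(z)|,
  \qquad x,y,z\in E.
$$
On an interval this is the usual condition on symmetric triples.

\section{Fertile maps}\label{sec 2}

We will use the following standard facts, see \cite{CE,MS,MT}.

\begin{enumerate}
\item[(F1)] If $f\in\UU_\ell$ has an aperiodic kneading sequence, then its
cycles are repelling and the preimages of $0$ are dense.%
\footnote{This follows from Singer's theorem and the absence of wandering
intervals. The latter holds for all real $\ell>1$ \cite{SV}; note that
$f=c_1-|\phi|^\ell$ near $0$, with a $C^2$ diffeomorphism $\phi$.}
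Two maps, each in $\UU_\ell$ or a tent map, with the same aperiodic kneading
sequence are conjugate by a unique homeomorphism. It is increasing and odd.

\item[(F2)] A unimodal map of entropy $\log s>0$ is semiconjugate to $T_s$ by
a monotone map fixing $0$. So its kneading sequence is $\nu_s$, unless $0$ is
periodic for $T_s$. Entropy is a non-decreasing function of the kneading
sequence.

\item[(F3)] For an aperiodic kneading sequence $\nu$, the conditions
$\nu(f)<\nu$ and $\nu(f)>\nu$ are open in the $C^1$ topology on $\UU_\ell$.

\item[(F4)] Let $\sqrt2<s<2$. Every subinterval of the core of $T_s$ is mapped
onto the core by some iterate, and periodic points are dense in the core.
Every interior point of the domain eventually lands in the interior of the
core. The slopes for which $0$ is periodic are dense in $(\sqrt2,2)$.
\end{enumerate}

Let $f$ be a tent map or a map in $\UU_\ell$, and let $W$ be an open interval.
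Suppose that $f^{n-1}$ maps some open interval $J\ni c_1$ homeomorphically onto
$W$. In analogy with \cite{AKLS}, we call $f^{-1}(J)$ a {\it child} of $W$. Its
{\it time} is $n$ and its {\it value} is $c_n\in W$. Its {\it sign} is $+1$ if
$f^n$ has a local minimum at $0$, and $-1$ otherwise. The intervals $f^j(J)$,
$0\le j<n-1$, do not contain $0$, so $f^{n-1}:J\to W$ is a diffeomorphism.

We call $f$ {\it fertile} if there is an open interval $W\ni0$ such that, for
each sign, the values of the children of $W$ with that sign are dense in $W$.
Any smaller neighborhood of $0$ then has the same property. Fertility is a
topological invariant.

Let $\Sigma$ be the set of $s\in(\sqrt2,2)$ such that $T_s$ is fertile and its
critical orbit is dense in the core $[1-s,1]$. Since $T_s$ is expanding,
$\nu_s$ is aperiodic for $s\in\Sigma$.

\begin{prop}\label{typical}
The set $\Sigma$ has full measure in $(\sqrt2,2)$.
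\end{prop}

Brucks and Misiurewicz \cite{BM} proved that for almost every
$s\in(\sqrt2,2)$ the critical orbit of $T_s$ is dense in the core. We will pass
from density to fertility by parameter estimates of the kind used in their
paper. Let $g_s(y)=(1-y)/s$ be the decreasing inverse branch of $T_s$.

\begin{lemma}\label{many}
If the critical orbit of $T_s$ is dense in the core, then $W=(1-s,1)$ has
children with arbitrarily large time.
\end{lemma}

\begin{proof}
We have $g_s(W)=(0,1)\subset W$. So for any $k$, the interval $V=g_s^k(W)$ lies
in $W$, and $T_s^k:V\to W$ is a homeomorphism. Let $n\ge1$ be minimal with
$c_n\in V$. For $1\le j<n$, let $V_j$ be the component of $T_s^{-(n-j)}(V)$
containing $c_j$. If $0\in V_j$, then $c_{n-j}\in V$, contrary to the choice of
$n$. Hence $T_s^{n-1}:V_1\to V$ is a homeomorphism, and $W$ has a child with
time $n+k$.
\end{proof}

\begin{lemma}\label{holes}
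Let $s_0\in(\sqrt2,2)$, and let the critical orbit of $T_{s_0}$ be dense in the
core. Then there is a sign $\sigma$ with the following property. For any open
intervals $V\subset W'\Subset(1-s_0,1)$ there are $C,\gamma>0$ and arbitrarily
large $n$ such that
$$
   \Delta_n=\{s:\ |s-s_0|\le Cs_0^{-n}\}
$$
contains an interval of length $\gamma s_0^{-n}$ consisting of slopes for which
$W'$ has a child of sign $\sigma$ with value in $V$.
\end{lemma}

\begin{proof}
Here $c_j=T_{s_0}^j(0)$. Let $\epsilon_j=\sgn c_j$,
$\theta_j=(-1)^j\epsilon_1\cdots\epsilon_j$, $\theta_0=1$. Define polynomials
by $P_1=1$ and $P_{j+1}(s)=1-\epsilon_j sP_j(s)$. Then
$P_n(s_0)=c_n\in[-1,1]$ and
$$
   P_n(s)=\theta_{n-1}s^{n-1}D_n(s),\qquad
   D_n(s)=\sum_{j=0}^{n-1}\theta_js^{-j}.
$$
Near $s_0$ the $D_n$ converge, with their derivatives, to an analytic function
$D$.

Let us check that $D'(s_0)\ne0$. At $s=s_0$ we have
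$|P'_{j+1}|\ge s|P'_j|-1$. So if $|P_j'|>1/(s-1)$ for one $j$, then
$\liminf s^{-n}|P'_n|>0$, which gives $D'(s_0)\neq 0$. If $s>3/2$, we use
$P_3=1+s-s^2$, for which $|P_3'|>2>1/(s-1)$. If $\sqrt2<s\le3/2$, then $P_3>0$
and $P_4=(s-1)^2(s+1)>0$, so
$$
   |P_5'|=P_4+sP_4'>s(3s+1)(s-1)>3>1/(s-1).
$$

As $n\to\infty$ we have, uniformly for bounded $u$,
$$
   P_n(s_0+us_0^{1-n})=c_n+\theta_{n-1}D'(s_0)\,u+o(1).
$$
Hence there are $C,\gamma>0$ such that for all large $n$, the interval
$\Delta_n$ has a subinterval of length $\gamma s_0^{-n}$ on which
$P_n(s)\in V$.

By Lemma \ref{many}, for $T_{s_0}$ the interval $W=(1-s_0,1)$ has infinitely
many children of some sign $\sigma$. Let $n$ be the time of one of them, so
that $\sigma=-\theta_{n-1}$. For $s\in\Delta_n$ define intervals
$$
   J_n(s)=W',\qquad J_j(s)=\epsilon_j\, g_s(J_{j+1}(s)),\quad 1\le j<n .
$$
We claim that for large $n$, each $J_j(s)$ with $j<n$ lies on the same side of
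$0$ as $c_j$. Since the maps $g_s$ are uniform contractions, the endpoints of
$J_j(s)$ are Lipschitz in $s$, uniformly in $j$ and $n$. So they move by
$O(s_0^{-n})$ as $s$ ranges over $\Delta_n$. For $s=s_0$, the pullback of $W$
containing $c_j$ avoids $0$. Hence $J_j(s_0)$ lies on the correct side, at
distance at least $s_0^{j-n}\dist(W',\partial W)$ from $0$. This proves the
claim for $j\ge j_0$, with $j_0$ independent of $n$. For $j<j_0$ it holds
because $J_j(s)$ shrinks to $c_j\ne0$ as $n\to\infty$.

Thus $T_s$ maps each $J_j(s)$ affinely onto $J_{j+1}(s)$. If $P_n(s)\in V$,
then $P_j(s)\in J_j(s)$ for all $j$, and in particular $1\in J_1(s)$. So $W'$
has a child with time $n$, sign $\sigma$ and value $P_n(s)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typical}]
Given open intervals $V\subset W'$ with rational endpoints and a sign $\sigma$,
let $E(V,W',\sigma)$ be the closure of the set of slopes for which $W'$ has no
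child of sign $\sigma$ with value in $V$. For each of these countably many
sets, discard those of its points that are not its Lebesgue density points.
Discard also the slopes whose critical orbit is not dense in the core. By
\cite{BM}, we have discarded a null set.

Let $s\in(\sqrt2,2)$ be a remaining slope, and let $\sigma$ be given by Lemma
\ref{holes}. Fix a rational interval $W'$ with
$[0,1/s]\subset W'\Subset(1-s,1)$. For any rational $V\subset W'$, the lemma
shows that $s$ is not a density point of $E(V,W',\sigma)$, so $s$ does not
belong to this set. Hence the values of the children of $W'$ of sign $\sigma$
are dense in $W'$.

Take an open interval $W\ni0$ with $W\cup g_s(W)\subset W'$. A child of $W'$
with value in $W$ restricts to a child of $W$ of the same sign. A child of $W'$
with value $c_n\in g_s(W)$ gives a child of $W$ with value $c_{n+1}$ and the
opposite sign. So $T_s$ is fertile.
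\end{proof}

\section{Compact families of lifts}\label{sec 3}

In this section all homeomorphisms and affine maps are increasing. Given a
homeomorphism $H$ of $\R$, a point $v\in\R$ and a sign $\sigma$, define the
{\it lift}
$$
   L_{v,\sigma}H(x)=\sgn(x)\,\bigl|H(v+\sigma|x|^\ell)-H(v)\bigr|^{1/\ell}.
$$
It is the odd homeomorphism obtained by lifting $H$ through the folds
$x\mapsto v+\sigma|x|^\ell$ and $x\mapsto H(v)+\sigma|x|^\ell$.

A family $\HH$ of homeomorphisms of $\R$ is called {\it stable} if
\begin{enumerate}
\item its members are $M$-qs, with a common $M$;
\item it is invariant under pre- and post-composition with affine maps, and
contains every homeomorphism of $\R$ that is a locally uniform limit of its
members;
\item it contains all lifts of its members.
\end{enumerate}

\begin{thm}\label{affine}
If $1<\ell<2$, then every stable family consists of affine maps.
\end{thm}

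Recall that the $M$-qs homeomorphisms of $\R$ fixing $0$ and $1$ form a compact
set \cite[Ch.~IV]{A}. In particular, $H(x)/H(y)\to0$ as $x/y\to0$, uniformly
over $M$-qs homeomorphisms fixing $0$.

The first step is to show that a stable family admits M\"obius changes of
variable on half-lines. A lift with a distant critical value is close to a
small step of the flow $\dot y=-y^2$, and we compose many such steps, as in a
passage near a parabolic point.

\begin{lemma}\label{moebius}
Let $\ell>1$, let $\HH$ be a stable family, $H\in\HH$ and $p\in\R$. Then there
is $H^*\in\HH$ such that
$$
   H^*\Bigl(-\frac1{y-p}\Bigr)=-\frac1{H(y)-H(p)}\qquad\text{for all } y>p.
$$
\end{lemma}

\begin{proof}
After affine changes we may assume that $p=-1$, $H(-1)=-1$ and $H(0)=0$. For
$R>0$ let
$$
   q_R(y)=\ell R\bigl((1+y/R)^{1/\ell}-1\bigr),\qquad y\ge-R,
$$
and let $\kappa=(\ell-1)/(2\ell)>0$. By Taylor's formula,
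\begin{equation}\label{step}
   \frac1{q_R(y)}=\frac1y+\frac\kappa R\Bigl(1+O\Bigl(\frac{|y|}R\Bigr)\Bigr),
   \qquad 0<|y|\le R/2 .
\end{equation}

Fix a large integer $N$, and let $R=\kappa N$. We define maps
$H_0=H,H_1,\dots,H_N$ in $\HH$, which fix $0$ and depend on $N$. Given $H_j$,
let $R_j=-H_j(-R)>0$. The lift $L_{-R,+1}H_j$ takes $(y+R)^{1/\ell}$ to
$(H_j(y)+R_j)^{1/\ell}$. Composing it with affine maps, we obtain
$H_{j+1}\in\HH$ such that
$$
   H_{j+1}\circ q_R=q_{R_j}\circ H_j\quad\text{on }[-R,\infty).
$$

Fix $y>-1$, $y\ne0$, and let $y_0=y$, $y_{j+1}=q_R(y_j)$. The numbers $1/y+t$,
$0\le t\le1$, are bounded away from zero. So for large $N$, (\ref{step}) shows
by induction that $y_0,\dots,y_N$ are defined and bounded independently of $N$,
and that $1/y_j=1/y+j/N+O(j/N^2)$. In particular, $y_N\to y/(1+y)$.

The points $z_j=H_j(y_j)$ have the sign of $y$ and satisfy
$z_{j+1}=q_{R_j}(z_j)$. Since $H_j$ is $M$-qs and $y_j/R\to0$, we have
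$z_j/R_j\to0$ as $N\to\infty$, uniformly in $j$. By (\ref{step}) again,
\begin{equation}\label{target}
   \frac1{z_N}=\frac1{H(y)}+(1+o(1))\,\tau_N,\qquad
   \tau_N=\sum_{j=0}^{N-1}\frac\kappa{R_j}>0 .
\end{equation}
The number $\tau_N$ does not depend on $y$. For $y=-1/2$ the left-hand side is
negative, so the $\tau_N$ are bounded. Pass to a subsequence along which
$\tau_N\to\tau\ge0$. For $y=1$, both $y_N$ and $z_N=H_N(y_N)$ then have finite
positive limits. So along a further subsequence, $H_N$ converges to some
$G\in\HH$. By (\ref{target}),
$$
   \frac1{G(y/(1+y))}=\frac1{H(y)}+\tau,\qquad y>-1,\ y\ne0 .
$$

Let $y\downarrow-1$. As $G$ is a homeomorphism of $\R$, the left-hand side
tends to $0$. Hence $\tau=1$, that is,
$$
   G\Bigl(1-\frac1{1+y}\Bigr)=1-\frac1{1+H(y)},\qquad y>-1.
$$
We take $H^*(x)=G(x+1)-1$.
\end{proof}

Let $\HH_0$ be the compact set of odd maps in $\HH$ that fix $1$, and let
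$$
   \Phi(t)=\frac2\ell\,\log\coth\frac t2,\qquad t>0 .
$$

\begin{lemma}\label{quadr}
Let $\HH$ be a stable family, $H\in\HH_0$, $t>0$, and $H(e^t)=e^{\tl t}$. Then
there is $\hat H\in\HH_0$ with $\hat H(e^{\Phi(t)})=e^{\Phi(\tl t)}$.
\end{lemma}

\begin{proof}
Let $b=e^t$ and $\tl b=e^{\tl t}$. The map $H$ takes $-b,-1,1,b$ to
$-\tl b,-1,1,\tl b$. Let $m(y)=-1/(y+b)$ and $\tl m(y)=-1/(y+\tl b)$. Lemma
\ref{moebius} with $p=-b$ gives $H^*\in\HH$ such that
$H^*\circ m=\tl m\circ H$ on $(-b,\infty)$. Define $x_1,x_2>0$ by
$$
   x_1^\ell=m(b)-m(1)=\frac{b-1}{2b(b+1)},\qquad
   x_2^\ell=m(b)-m(-1)=\frac{b+1}{2b(b-1)},
$$
and define $\tl x_1,\tl x_2$ in the same way from $\tl b$. The lift
$G=L_{m(b),-1}H^*$ is odd and takes $x_i$ to $\tl x_i$. Since
$$
   \frac{x_2}{x_1}=\Bigl(\frac{b+1}{b-1}\Bigr)^{2/\ell}=e^{\Phi(t)},\qquad
   \frac{\tl x_2}{\tl x_1}=e^{\Phi(\tl t)},
$$
the map $\hat H(x)=G(x_1x)/\tl x_1$ is as required.
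\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
Endow $(0,\infty)$ with the metric
$$
   d(t,t')=|\log\sinh t-\log\sinh t'|,
$$
whose length element is $\coth t\,dt$. The map $\psi(t)=\log\coth(t/2)$
satisfies $\sinh\psi(t)=1/\sinh t$, so it is an isometry. The function
$t\coth t$ is strictly increasing, so $k\coth kt>\coth t$ for $k>1$. Thus
multiplication by $k=2/\ell>1$ strictly increases distances, and
\begin{equation}\label{expand}
   d(\Phi(t),\Phi(t'))>d(t,t')\qquad\text{for } t\ne t' .
\end{equation}

Being a decreasing homeomorphism of $(0,\infty)$, the map $\Phi$ has a fixed
point $t_*$. The set
$$
   E=\{\log H(e^{t_*}):\ H\in\HH_0\}\subset(0,\infty)
$$
is compact, and $\Phi(E)\subset E$ by Lemma \ref{quadr}. Applying
(\ref{expand}) to $t_*$ and a point of $E$ farthest from it, we see that
$E\subset\{t_*\}$.

Now let $H\in\HH$, $v\in\R$ and $r>0$, and let $G=L_{v,+1}H$. The map
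$x\mapsto G(r^{1/\ell}x)/G(r^{1/\ell})$ belongs to $\HH_0$, so it fixes
$e^{t_*}$. With $a=e^{\ell t_*}>1$, this means that
\begin{equation}\label{ratio}
   H(v+ar)-H(v)=a\,\bigl(H(v+r)-H(v)\bigr).
\end{equation}
Let $A$ be the affine map that agrees with $H$ at the endpoints of a given
compact interval. If $(v,v+ar)$ were a component of the set $\{H\ne A\}$ in
that interval, then (\ref{ratio}) would give $H(v+r)=A(v+r)$, a contradiction.
So $H$ is affine.
\end{proof}

\begin{rem}
The assumption $\ell<2$ was used only in (\ref{expand}). For $\ell=2$, the map
$\Phi$ is a form of the classical Landen transformation. The upper half-plane
with vertices $\pm1,\pm b$ is conformally a rectangle, and the construction of
Lemma \ref{quadr} doubles it across a side. Two steps give a similar rectangle,
as happens for a Latt\`es map. The factor $2/\ell$ destroys this neutrality.
\end{rem}

\section{Blow-up Argument}\label{sec 4}

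From now on $1<\ell<2$. The following result is the main part of the Dichotomy
Theorem.

\begin{thm}\label{smooth}
Let $f,\tl f\in\UU_\ell$ have kneading sequence $\nu_s$ with $s\in\Sigma$, and
let $h$ be the conjugacy, $h\circ f=\tl f\circ h$. If $h$ is quasisymmetric on
some interval, then it is a $C^3$ diffeomorphism of $(-1,1)$. If moreover
$\varphi$ and $\tl\varphi$ are real analytic, then so is $h$ on $(-1,1)$.
\end{thm}

\subsection{Blow-ups of a conjugacy}

Let $f$, $\tl f$ and $h$ be as in Theorem \ref{smooth}. By (F1), both maps are
conjugate to $T_s$, and $h$ is quasisymmetric near some point $z$ with
$f^m(z)=0$. Since $0$ is not periodic, $f^m$ and $\tl f^m$ are local
diffeomorphisms at $z$ and $h(z)$. So $h$ is $M$-qs on some open interval
$W\ni0$. We shrink $W$ so that it lies in the core and has the property in the
definition of fertility. Fix a compact neighborhood $W_0\subset W$ of $0$.

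A {\it blow-up} of $h$ is a homeomorphism of $\R$ that is a locally uniform
limit of maps
\begin{equation}\label{blow}
   H_k(x)=\frac{h(x_k+a_kx)-y_k}{b_k},
\end{equation}
where $y_k\in\R$, $a_k,b_k>0$, $a_k\to0$ and $\dist(x_k,W_0)\to0$. Then also
$b_k\to0$, since $h$ is uniformly continuous and the limit is not constant.

\begin{lemma}\label{stable}
The blow-ups of $h$ form a stable family.
\end{lemma}

\begin{proof}
Blow-ups are $M$-qs. The family is clearly invariant under affine changes, and
it is closed by the diagonal argument. It remains to treat lifts.

Let $H=\lim H_k$ be as in (\ref{blow}), and fix $v$ and $\sigma$. By fertility,
for large $k$ there is a child of $W$ of sign $\sigma$, with some time $n_k$,
whose value is
$$
   w_k=x_k+a_kv_k,\qquad v_k\to v .
$$
The points $w_k$ stay in a compact subset of $W$. Let $G_k:W\to J_k\ni c_1$ be
the corresponding inverse branch of $f^{n_k-1}$. It has non-negative Schwarzian
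derivative, so $|G_k'|^{-1/2}$ is concave. This gives the Koebe estimate
$$
   |G_k''(y)/G_k'(y)|\le 2/\dist(y,\partial W).
$$
As $J_k\subset[-1,1]$, the derivatives $G_k'$ are also uniformly bounded on
compact subsets of $W$.

By the definition of the sign, $G_k$ maps the points $y\in W$ with
$\sigma(y-w_k)\ge0$ into $[-1,c_1]$, the range of $\varphi$. So
$\Psi_k=\varphi^{-1}\circ G_k$ is defined at these points, and $\Psi_k(w_k)=0$.
Both $\Psi_k'$ and $\Psi_k''/\Psi_k'$ are uniformly bounded on a one-sided
neighborhood of $w_k$ of definite size. Therefore, uniformly for bounded
$u\ge0$,
$$
   X_k(u):=\Psi_k(w_k+\sigma a_ku^\ell)^{1/\ell}=\rho_ku\,(1+o(1)),
   \qquad \rho_k=|a_k\Psi_k'(w_k)|^{1/\ell}\to0 .
$$
The same argument for $\tl f$ and the corresponding child of $h(W)$ gives
$$
   \tl X_k(u):=\tl\Psi_k(h(w_k)+\sigma b_ku^\ell)^{1/\ell}
   =\tl\rho_ku\,(1+o(1)).
$$

The point $X_k(u)$ is the non-negative point of the child that $f^{n_k}$ takes
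to $w_k+\sigma a_ku^\ell$, and similarly for $\tl X_k$. Since $h$ is a
conjugacy,
$$
   h(X_k(u))=\tl X_k(\tl u_k),\qquad
   \tl u_k=|H_k(v_k+\sigma u^\ell)-H_k(v_k)|^{1/\ell}\to L_{v,\sigma}H(u).
$$
As $h$ is monotone and odd, and $L_{v,\sigma}H$ is continuous, it follows that
$h(\rho_kx)/\tl\rho_k\to L_{v,\sigma}H(x)$ locally uniformly on $\R$. So the
lift is a blow-up.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
By Lemma \ref{stable} and Theorem \ref{affine}, all blow-ups of $h$ are affine.

By (F4) there is a periodic point $p\in W_0$. Let $q$ be twice its period, and
let $\lambda,\tl\lambda>1$ be the multipliers of $f^q$ at $p$ and of $\tl f^q$
at $h(p)$. Let $\Lambda$ be the local $C^3$ linearizing chart, so that
$\Lambda(0)=p$, $\Lambda'(0)=1$ and $f^q(\Lambda(x))=\Lambda(\lambda x)$. Let
$\tl\Lambda$ be the analogous chart at $h(p)$. The germ
$H=\tl\Lambda^{-1}\circ h\circ\Lambda$ satisfies
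$H(\lambda x)=\tl\lambda H(x)$, and this equation extends it to a homeomorphism
of $\R$. We have
$$
   \tl\lambda^k\bigl(h(p+\lambda^{-k}x)-h(p)\bigr)\to H(x)
$$
locally uniformly. So $H$ is a blow-up, and hence it is linear. Thus $h$ is a
$C^3$ diffeomorphism on an open interval $U\ni p$.

Let $y$ be an interior point of the core. By (F4), $f^m(U)$ covers the core for
some $m$. The function $f^m-y$ has finitely many zeros and takes both signs on
$U$, so it changes sign at some $x\in U$. All critical points of $f^m$ are
local extrema. Hence $f^m$ is a local diffeomorphism at $x$, and so is
$\tl f^m$ at $h(x)$. The equation $h\circ f^m=\tl f^m\circ h$ shows that $h$ is
a $C^3$ diffeomorphism near $y$.

Any other point of $(-1,1)$ lands in the interior of the core, and its orbit
avoids $0$ until then. So $h$ is a $C^3$ diffeomorphism near that point too. If
$\varphi$ and $\tl\varphi$ are analytic, then so are all the charts and branches
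that we have used.
\end{proof}

\begin{proof}[Proof of the Dichotomy Theorem]
All assertions but the last follow from Proposition \ref{typical}, (F1), (F2)
and Theorem \ref{smooth}. They imply that the multiplier of the fixed point
$p\in(0,1)$ is a quasisymmetric invariant. We will show that it takes infinitely
many values in the class of $\nu_s$.

For $0<\delta\le1$ and $1\le a\le2$, the M\"obius map
$$
   \varphi(u)=-1+a\,\frac{1-u}{1-u+\delta u}
$$
defines a map $f\in\UU_\ell$. We have $c_1=0$ for $a=1$ and $c_1=1$ for $a=2$.
So by (F3) there is $a=a(\delta)$ with $\nu(f)=\nu_s$. Let $u=p^\ell$ and
$Q=1-u+\delta u$. Then $1+p=a(1-u)/Q$ and $a-1-p=a\delta u/Q$. Hence
$$
   1<|f'(p)|=\frac{\ell p^{\ell-1}a\delta}{Q^2}
   =\frac{\ell(1+p)(a-1-p)}{a\,p\,(1-p^\ell)}
   \le\frac{\ell\,(1-p^2)}{2p\,(1-p^\ell)} .
$$
The first inequality gives $(1-u)^2<2\ell\delta$, so $p\to1$ as $\delta\to0$.
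The last expression then tends to $1$. Thus the numbers $|f'(p)|$ exceed $1$
and tend to $1$.
\end{proof}

\subsection{Infinitely renormalizable maps}

We use the $*$-product of kneading theory \cite[\S II.2]{CE}. If $AC$ is the
kneading sequence of a map with periodic critical point, then
$\nu\mapsto A*\nu$ is increasing and continuous. If $f\in\UU_\ell$ has kneading
sequence $A*\nu$ with $\nu$ aperiodic, then $f$ is renormalizable of type $A$.
Its renormalization, rescaled linearly to $[-1,1]$, has kneading sequence $\nu$.
It belongs to $\UU_\ell$, by (F1) and the chain rule for the Schwarzian
derivative.

Fix $s\in\Sigma$. A sequence {\it of level} $k\ge0$ is one of the form
$$
   \nu=A_1*\dots*A_k*\nu_s,
$$
where each $A_iC$ is the kneading sequence of a tent map with periodic critical
point. For a map with this kneading sequence, let $I$ be the restrictive
interval on which the return map has kneading sequence $\nu_s$. Theorem
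\ref{smooth} applies to these return maps.

Such a sequence $\nu$ is a limit from above of sequences
$A_1*\dots*A_k*A*\nu_s$ of level $k+1$. Indeed, by (F4) we can take
$AC=\nu_{s'}$ with $s'\downarrow s$. Then $A*\nu_s\to\nu_s$. Moreover
$A*\nu_s>\nu_s$, because the entropy of the former is at least $\log s'$.

Consider the real affine Banach space of functions $\varphi$ that are
holomorphic in the disk $\{|u|<2\}$, continuous on its closure, real on the real
line, and satisfy $\varphi(1)=-1$. Let $\OO$ be the open subset given by
$$
   \varphi'<0\ \text{ and }\ S\varphi<0\ \text{ on }[0,1],\qquad
   \varphi(0)<1,\qquad \ell|\varphi'(1)|>1 .
$$
We regard $\OO$ as a subset of $\UU_\ell$. Let us say that a connected open set
$B\subset\OO$ {\it straddles} $\nu$ if it contains both a map with a smaller
kneading sequence and a map with a larger one.

\begin{lemma}\label{pair}
Let $B$ and $\tl B$ straddle a sequence $\nu$ of level $k$. Then there are
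$f\in B$ and $\tl f\in\tl B$ with kneading sequence $\nu$ such that
\begin{enumerate}
\item both are limits of maps in $\OO$ with kneading sequence larger than $\nu$;
\item the conjugacy between them is not quasisymmetric on any subinterval of
$I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=\{g\in\OO:\ \nu(g)>\nu\}$. By (F3), $\Omega$ is open, and the maps
in its relative boundary $\partial\Omega$ have kneading sequence $\nu$. Both $B$
and $\tl B$ meet $\partial\Omega$. Choose $f\in B\cap\partial\Omega$ and two
distinct cycles of $f$ that meet the interior of $I$. By Theorem \ref{smooth},
it is enough to find $\tl f\in\tl B\cap\partial\Omega$ for which one of the
corresponding cycles has a different multiplier.

Suppose that there is none, and let $g\in\tl B\cap\partial\Omega$. The two
cycles of $g$ are repelling. So they persist, with the same itineraries, in a
neighborhood $N\subset\tl B$ of $g$, and their multipliers define a smooth map
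$\mu:N\to\R^2$.

The map $\mu$ is a submersion at $g$. Indeed, as $x$ runs over the two cycles,
the numbers $|x|^\ell\in(0,1)$ are distinct, since $g$ is injective on periodic
points. Take a real polynomial that vanishes at $1$ and at all these numbers,
and whose derivative vanishes at all of these numbers but one. Adding its
multiples to $\varphi$ changes one multiplier at a non-zero rate and preserves
the other.

Hence $Z=\mu^{-1}(\mu(g))$ is a submanifold of codimension two near $g$. After
shrinking $N$, the set $N\setminus Z$ is connected and dense in $N$. By (F1),
cycles of maps in $\partial\Omega$ are determined by their itineraries, so our
assumption gives $N\cap\partial\Omega\subset Z$. Thus $N\setminus Z$ meets
$\Omega$ and avoids $\partial\Omega$. It is therefore contained in $\Omega$, and
$N\subset\overline\Omega$.

It follows that $\tl B\cap\overline\Omega$ is open and closed in $\tl B$, so
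$\tl B\subset\overline\Omega$. But $\tl B$ contains a map with kneading sequence
smaller than $\nu$, a contradiction.
\end{proof}

\begin{proof}[Proof of the Non-Rigidity Theorem]
We construct inductively sequences $\nu^k=A_1*\dots*A_k*\nu_s$ and sets $B_k$,
$\tl B_k$ straddling $\nu^k$. Let $B_0=\tl B_0$ be the component of $\OO$
containing the path
$$
   \varphi(u)=-1+a\,(1-u/2-u^2/2),\qquad 1\le a<2 .
$$
It straddles $\nu^0=\nu_s$, since $c_1=0$ for $a=1$ and $c_1\to1$ as $a\to2$.

Given $B_k$ and $\tl B_k$, let $f_k$ and $\tl f_k$ be provided by Lemma
\ref{pair}. The critical orbit of $f_k$ is dense in a subinterval of $I$, on
which the conjugacy is continuous but not quasisymmetric. So there are indices
$i,j,m$, depending on $k$, such that
\begin{equation}\label{triple}
   |c_i-c_j|<|c_j-c_m|,\qquad |\tl c_i-\tl c_j|>k\,|\tl c_j-\tl c_m| .
\end{equation}
Let $B_{k+1}$ and $\tl B_{k+1}$ be open balls of radius less than $2^{-k}$,
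centered at $f_k$ and $\tl f_k$, whose closures lie in $B_k$ and $\tl B_k$. We
take them so small that (\ref{triple}) holds for all pairs in
$B_{k+1}\times\tl B_{k+1}$, and that the first $k$ kneading symbols are constant
on them. Each ball contains a map with kneading sequence $\nu^k$ and a map with
a larger one. So both straddle a sequence
$\nu^{k+1}=A_1*\dots*A_{k+1}*\nu_s$ that is larger than $\nu^k$ and close enough
to it.

The two nests of balls shrink to maps $f,\tl f\in\OO$. Both have kneading
sequence $\lim\nu^k=A_1*A_2*\cdots$. So they are infinitely renormalizable, and
they are conjugate by (F1). The conjugacy takes $c_n$ to $\tl c_n$. By
(\ref{triple}), it is not $k$-qs on the postcritical set for any $k$.
\end{proof}

\subsection{Final Remarks}

\mbox{}

\smallskip $\bullet$
For irrational $\ell\in(1,2)$ and $s\in\Sigma$, {\it no two distinct maps} in
$\UU_\ell$ with analytic $\varphi$ and entropy $\log s$ are quasisymmetrically
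conjugate. Indeed, by Theorem \ref{smooth} such a conjugacy $h$ is an analytic
diffeomorphism of $(-1,1)$. For small $x>0$ we have
$$
   \bigl(h(x)/x\bigr)^\ell=F(x^\ell)/x^\ell,\qquad
   F=\tl\varphi^{-1}\circ h\circ\varphi .
$$
The left-hand side is a power series in $x$, and the right-hand side is a power
series in $x^\ell$. Their first non-constant terms cannot have the same
exponent, so both sides are constant. Hence $h$ is linear, and so it is the
identity.

\smallskip $\bullet$
For even $\ell$, the restrictions to $\R$ of the $K$-quasiconformal maps of the
plane that preserve the upper half-plane and commute with complex conjugation
form a stable family. This is the basis of the usual pullback argument. For the
remaining orders $\ell>2$, the map $\Phi$ contracts the metric $d$, and our
obstruction disappears. However, Lemma \ref{stable} holds for every $\ell>1$, and
the assumption $\ell<2$ enters \S\ref{sec 4} only through Theorem \ref{affine}.
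So quasisymmetric rigidity can hold in $\UU_\ell$ only if some stable family
contains a non-affine map. We do not know whether such a family exists for
$\ell=3$.

\end{document}
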